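# Universality of the local spectrum for a fixed matrix plus small random noise: a row-deletion approach

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M_n$ be an arbitrary deterministic matrix of norm at most one, and let $X_n$ have iid complex entries of variance $1/n$. We show that the eigenvalues of $M_n+\delta_nX_n$, seen from a typical eigenvalue on the scale of their spacing, converge to the Ginibre process whenever $\delta_n\sqrt{\log n}\to\infty$. The limit depends neither on $M_n$ nor on the law of the entries. The threshold is sharp: for every other sequence $\delta_n\le1$ there is a counterexample. For polynomially small noise we prove the same conclusion under a deterministic condition on $M_n$, which we verify for block diagonal nilpotent matrices. The proof deletes slightly more than $\sqrt n$ rows and follows the kernel of the remaining rows as the spectral parameter moves.

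## 1 Introduction

Let $M_n$ be a deterministic $n$ by $n$ complex matrix with $\|M_n\|\le1$, let $0<\delta_n\le1$, and let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of
$$B_n=M_n+\delta_nX_n .$$
The entries of $X_n$ are iid copies of $\xi/\sqrt n$, where $\xi$ is a fixed random variable with
$$\mathbb E\xi=\mathbb E\xi^2=0,\qquad \mathbb E|\xi|^2=1,\qquad \mathbb E|\xi|^p<\infty\ \text{ for all }p. \tag{1}$$
For example, $\xi$ may be uniform on $\{\pm1,\pm i\}$.

Vanishing noise can move the empirical spectral distribution (ESD) a long way. The nilpotent Jordan block $T_n$ has spectrum $\{0\}$, yet noise of size $n^{-100}$ sends most eigenvalues to the unit circle. Śniady [17] and Guionnet, Wood and Zeitouni [11] studied this effect for Gaussian noise. Wood [22] asked whether the type of noise matters, and proved under a stability condition that the limiting ESD does not depend on it. For later work see [3, 9, 21] and the survey [2].

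This paper takes up the same question on the scale of individual eigenvalues. Call a matrix *standard Gaussian* if its entries are iid standard complex Gaussians. The eigenvalues of a large square standard Gaussian matrix converge in distribution, in the vague topology, to the *Ginibre process* $\Xi$, a simple stationary point process of intensity $1/\pi$ [10]. We write $\Xi^0$ for its Palm version, which is $\Xi$ seen from one of its points.

When $M_n=0$, Tao and Vu [20] proved that the local statistics are those of the Gaussian case if four moments match. Maltsev and Osman [14] removed the matching condition in the bulk; see [6] for real entries. For Gaussian noise and suitable $M_n\ne0$, bulk results appear in [1, 23], and [14] gives a criterion in terms of products of resolvents of $M_n$. The edge was treated in [4] for noise of fixed size. Very small noise can produce other point processes [15], and work in physics predicts that polynomially small noise leaves a diagonal matrix with two-dimensional spectrum localized [5]. It is therefore natural to ask how much noise makes *every* matrix look locally like a Gaussian one.

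To state the answer we need the local density. We drop the subscript $n$, write $\tau=\frac1n\operatorname{tr}$, and set
$$\ell(z,y)=\tau\log\big((M-z)^*(M-z)+y\big),\qquad V(z)=\sup_{y>0}\big(\ell(z,y)-y/\delta^2\big).$$
Let $\Omega$ be the open set where the supremum is attained. The maximizer $\omega(z)\le\delta^2$ solves $\ell_y=\delta^{-2}$. Put $\rho=\frac1{4\pi}\Delta V$ on $\Omega$, and $\omega=\rho=0$ elsewhere. Then $\rho$ is a probability density (Lemma 15). It is the density of the Brown measure of $M$ plus a free circular element of variance $\delta^2$ [24], though we will not use this. Let
$$\kappa(z)=\sqrt{\pi n\rho(z)} .$$
We say that $B_n$ is *locally Ginibre* if, for $\lambda$ chosen uniformly among the eigenvalues, the configuration $\{\kappa(\lambda)(\lambda_j-\lambda)\}_{j\le n}$ converges in distribution to $\Xi^0$.

**Theorem 1 (Sharp threshold for local universality).** *Let $\xi$ satisfy (1) and let $0<\delta_n\le1$. Then $B_n$ is locally Ginibre for every sequence $M_n$ with $\|M_n\|\le1$ if and only if*
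$$\delta_n^2\log n\to\infty .$$

To our knowledge the positive direction is new even for $\delta_n=1$. The counterexample in the negative direction cannot be repaired by any other choice of $\kappa$.

Below the threshold the answer depends on $M_n$. The following condition asks for many approximate eigenvectors at $z_0$, and asks that they continue holomorphically across a disk containing many eigenvalues.

**Definition 2 ($\phi$-regular).** A point $z_0$ is *$\phi$-regular* if $\omega(z_0)\ge\delta^2/\phi$ and there are a radius $r\le1$ with $r^2\rho(z_0)\ge1/\phi$ and a holomorphic matrix function $S$ on $|z-z_0|<r$ such that $S(z_0)=I$, $\|S(z)\|\le2$, and
$$\big\|\big((M-z)S(z)-(M-z_0)\big)v\big\|\le\delta\|v\|+\|(M-z_0)v\|\qquad\text{for all }v\in\mathbb C^n .$$

**Theorem 3 (Universality at regular points).** *There is an absolute constant $c>0$ with the following property. Let $\xi$ satisfy (1), let $\|M_n\|\le1$, and let $n^{-\gamma}\le\delta_n\le1$ for some constant $\gamma$. If $z_0=z_0(n)$ is $n^c$-regular, then $\{\kappa(z_0)(\lambda_j-z_0)\}_{j\le n}$ converges in distribution to $\Xi$.*

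The proof first inserts a small Gaussian component by moment matching, as in [8, 14, 20]. The new part is the treatment of that component. We delete $k\approx n^{0.53}$ rows on which the non-Gaussian part is small. The remaining rows are well conditioned, so their kernel moves almost linearly with $z$. Restricting the deleted rows to this kernel gives a $k$ by $k$ Gaussian pencil, whose zeros we show to be universal. Projecting a few rows onto the kernel of the others is an idea of Tao and Vu [19], who used it for the least singular value. The reduction also resembles the Grushin problems of [15, 21]. It needs neither formulas for correlation functions nor local laws for products of resolvents.

We prove convergence in distribution, and do not address convergence of correlation functions. Real noise is excluded by (1).

Section 2 gives two applications of Theorem 3. Section 3 reduces that theorem to Proposition 7, which is proved in Section 4 using three Gaussian lemmas established in Section 5. Theorem 1 and the applications are proved in Section 6.

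Throughout, $\|\cdot\|_2$ is the Hilbert–Schmidt norm, $\phi=n^c$, and $n$ is large. The letter $C$ denotes absolute constants. In particular, the exponent in $\phi^C$ does not depend on $c$, $\gamma$ or $\xi$, and we choose $c$ so small that each such power is at most $n^{10^{-5}}$. Other constants and logarithms are absorbed into $\phi$. We write $Y\prec a$ if $\mathbb P(|Y|>n^\epsilon a)\le n^{-K}$ for all fixed $\epsilon,K>0$ and large $n$, uniformly in deterministic parameters.

## 2 Application to general and to nilpotent matrices

When the noise is not too small, one can take $S=I$ in Definition 2.

**Theorem 4 (Bulk points).** *Let $\xi$ satisfy (1), and let $\|M_n\|\le1$ and $\delta_n\le1$. If $\omega(z_0)\ge n^{-c/3}$, then $z_0$ is $n^c$-regular for large $n$, and the conclusion of Theorem 3 holds.*

For fixed $\delta$ this covers every point at which $\omega$ stays bounded away from zero, whatever the structure of $M_n$. We will see that the points with $\omega<n^{-c/3}$ have $\rho$-measure $O(1/(\delta^2\log n))$. This is the origin of the threshold in Theorem 1.

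Next let $T_{b,n}$ be the direct sum of $n/(b+1)$ copies of $T_{b+1}$, where $b+1$ divides $n$. The limiting ESD of $T_{b,n}+n^{-\gamma}X_n$ depends on how $b$ compares with $\log n$ [9, 11, 22]. The local limit does not.

**Theorem 5 (Nilpotent blocks).** *Let $\xi$ satisfy (1), let $1\le b\le n^{o(1)}$, and let $\gamma>0$ be any constant. Then $T_{b,n}+n^{-\gamma}X_n$ is locally Ginibre.*

*Sketch.* In each block, $S(z)$ carries the approximate eigenvector $(1,z_0,\dots,z_0^b)$ to $(1,z,\dots,z^b)$. A radial computation shows that regular points carry almost all the mass of $\rho$. Details are in Section 6.

## 3 The replacement approach to proving universality

With $Q=((M-z)^*(M-z)+y)^{-1}$ and $P=((M-z)(M-z)^*+y)^{-1}$, differentiation gives
$$\ell_y=\tau Q,\qquad \ell_{yy}=-\tau Q^2,\qquad \ell_{z\bar z}=y\,\tau(PQ).$$
Hence on $\Omega$, at $y=\omega(z)$,
$$\pi\rho=\ell_{z\bar z}+\frac{|\ell_{zy}|^2}{|\ell_{yy}|}=y\,\tau(PQ)+\frac{|\tau((M-z)Q^2)|^2}{\tau Q^2}\le\tau Q=\delta^{-2}, \tag{2}$$
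where the inequality is Cauchy–Schwarz. Note also that $\Omega\subset\{|z|\le2\}$.

Fix a $\phi$-regular point $z_0$. We use the variable $w=(z-z_0)/r$, and put $A(w)=(M-z)/\delta$ and $\hat\rho(w)=r^2\rho(z)$. By the Schwarz lemma, for $|w|<1$,
$$\|S(w)-I\|\le3|w|,\qquad \|(A(w)S(w)-A(0))v\|\le|w|\,(\|v\|+\|A(0)v\|). \tag{3}$$

**Lemma 6.** *We have $\phi^{-1}\le\hat\rho(0)\le\phi^C$. Uniformly for $|w|\le n^{-1/4}$, we have $\omega(z)\ge\delta^2/(2\phi)$ and $\hat\rho(w)=(1+o(1))\hat\rho(0)$.*

*Proof.* Let $F_2(w)=S(w)(I+A(0)^*A(0))^{-1/2}$ and $F_1=AF_2$. Both are holomorphic with norm at most $3$. For $|w|<1/3$, the function
$$\hat\ell(w,y)=\tau\log(F_1^*F_1+yF_2^*F_2)$$
differs from $\ell(z,\delta^2y)$ by a harmonic function of $w$ alone.

The matrix inside the logarithm is at least $\min(1,y)$ at $w=0$. It is therefore at least $1/(4\phi)$ for $|w|\le\phi^{-2}$ and $1/(2\phi)\le y\le2$. There the first three derivatives of $\hat\ell$ are at most $\phi^C$.

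The function $y(w)=\omega(z)/\delta^2\le1$ solves $\hat\ell_y=1$, and at a solution $|\hat\ell_{yy}|\ge\hat\ell_y^2=1$. By the implicit function theorem and (2), $\hat\rho$, $\nabla\hat\rho$ and $\nabla y$ are at most $\phi^C$ as long as $y(w)\ge1/(2\phi)$. Since $y(0),\hat\rho(0)\ge1/\phi$, the lemma follows. ∎

Let $t=n^{-0.01}$. Take $\chi$ Bernoulli with mean $(1-t)^3$ and $\xi_G$ standard complex Gaussian, independent of each other and of $\xi$, and set
$$\tilde\xi=\frac{\chi\xi}{1-t}+\sqrt t\,\xi_G .$$
The mixed moments of $\tilde\xi$ and $\xi$ agree up to order three and differ by $O(t)$ at order four. Let $\tilde X$ have iid entries $\tilde\xi/\sqrt n$.

**Proposition 7.** *Theorem 3 holds with $\tilde X$ in place of $X$.*

The rest of this section deduces Theorem 3 from Proposition 7.

### 3.1 A local law

For a deterministic $A$, let $Z=A+X$ and
$$H=\begin{pmatrix}0&A\\A^*&0\end{pmatrix},\qquad W=\begin{pmatrix}0&X\\X^*&0\end{pmatrix},\qquad \mathcal G=(H+W-i\eta)^{-1}.$$
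The diagonal blocks of $\mathcal G$ are $i\eta(ZZ^*+\eta^2)^{-1}$ and $i\eta(Z^*Z+\eta^2)^{-1}$, and they have equal traces. Write $\langle\cdot\rangle=\frac1{2n}\operatorname{tr}$, $g=\langle\mathcal G\rangle$ and $\mathcal G_{xy}=x^*\mathcal Gy$.

Let $u>\eta$ be the unique solution of $1-\eta/u=\tau(A^*A+u^2)^{-1}$. Put $m=u-\eta$ and $\mathcal M=(H-iu)^{-1}$. Then $\langle\mathcal M\rangle=im$ and $m\le\min(1,1/\eta)$.

**Proposition 8.** *Let the variables $\sqrt nX_{ij}$ be independent and satisfy (1) uniformly. Suppose that $\tau(A^*A+\frac1{4\phi})^{-1}\ge1$. There is an absolute constant $C_0$ such that, with $\eta_0=\phi^{C_0}/n$ and for deterministic unit vectors $x,y$,*
$$|g-im|\prec\phi^{-2}\eta_0/\eta\quad(\eta_0\le\eta\le n^2),\qquad |\mathcal G_{xy}|\prec\phi\max(1,\eta_0/\eta)\quad(\eta>0).$$

The method is that of He, Knowles and Rosenthal [12]. We give the proof because we need the dependence on $\phi$.

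*Proof.* The hypothesis gives $u^2\ge1/(4\phi)$, so $\|\mathcal M\|\le\phi$. Put $\Lambda=g-im$, $\psi=(n\min(1,\eta))^{-1/2}$ and
$$D=\mathcal M(W+g)\mathcal G=\mathcal M-\mathcal G+\Lambda\mathcal M\mathcal G. \tag{4}$$

*Step 1.* Suppose that $|\mathcal G_{xy}|\prec\phi^2$ for all unit $x,y$ at some $\eta\in[1/n,n^2]$. We claim that
$$|D_{xy}|\prec\phi^C\psi,\qquad |\langle D\rangle|\prec\phi^C/(n\eta). \tag{5}$$

Let $(\mathcal D,\Psi)$ be either $(D_{xy},\psi)$ or $(\max(1,\eta)\langle D\rangle,\psi^2)$. In $\mathbb E|\mathcal D|^{2p}$, write one factor in the first form of (4) and the others in the second. Apply the cumulant expansion to each $W_{ab}$, where $a$ and $b$ lie in opposite halves of the index set.

A term of order $q\ge1$ has a coefficient $O(n^{-(q+1)/2})$ and $q$ derivatives in $W_{ab}$ or $W_{ba}$. For $q=1$ only $n^{-1}\partial/\partial W_{ba}$ occurs. When it falls on the resolvent next to $W_{ab}$, the result cancels the term $g\mathcal G$.

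Stopping at a large fixed order leaves a negligible remainder. Indeed, by the resolvent expansion the assumed bound survives changing one entry of $X$ by $2n^{-0.4}$, and entries larger than $n^{-0.4}$ have probability smaller than any power of $n$.

Consider any other term, and suppose the derivatives touch $j\le q$ of the remaining factors. We show that it is at most
$$\phi^{Cq}\,n^{-(q-j-3)_+/2}\,\Psi^{j+1}|\mathcal D|^{2p-1-j}.$$
This is at most $(\phi^{3C}\Psi)^{j+1}|\mathcal D|^{2p-1-j}$, so Young's inequality then gives (5). In the following counts we omit factors $\phi^{Cq}$ and use the identity $\|\mathcal Gx\|^2=\|\mathcal G^*x\|^2=\operatorname{Im}\mathcal G_{xx}/\eta$.

For $\mathcal D=D_{xy}$, the expanded factor contains $\sum_{a,b}\alpha_aW_{ab}\mathcal G_{by}$, with $\alpha_a=\mathcal M_{xa}$. Put
$$\beta_a=\psi+|\mathcal G_{ay}|+|\mathcal G_{xa}|+|(\mathcal M\mathcal G)_{xa}|,$$
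so that $\beta_a\prec1$ and $\sum_a\beta_a^2\prec n\psi^2$. Derivatives of $g$ are at most $\psi^2$. First derivatives of $\mathcal D$ are at most $\beta_a\beta_b$, and all derivatives of $\mathcal D$ and $\mathcal G_{by}$ are at most $\beta_a+\beta_b$. For $q\ge2$, Cauchy–Schwarz therefore bounds the sum over $a,b$ by
$$\begin{aligned}
\textstyle\sum|\alpha_a|(\beta_a+\beta_b)&\prec n^{3/2}\psi&&\text{if }j\le q-2,\\
\textstyle\sum|\alpha_a|\beta_b(\beta_a+\beta_b)&\prec n^{3/2}\psi^2&&\text{if }j=q-1,\\
\textstyle\sum|\alpha_a|\beta_a\beta_b^2&\prec n^{3/2}\psi^3&&\text{if }j=q.
\end{aligned}$$
Each bound suffices because $n^{-1/2}\le\psi$. For $q=j=1$ we sum over $a$ before taking absolute values. Differentiating a resolvent entry gives terms such as
$$n^{-1}\Big|\sum_a\alpha_a\mathcal G_{ay}\Big|\sum_b\beta_b^2\prec\psi^2 .$$
Differentiating $g$ gives $n^{-2}$ times an entry of a product of three resolvents and block projections, which is at most $(n\eta)^{-2}$.

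For the trace, a term of order $q$ is $n^{(1-q)/2}$ times an average over $a,b$. The averaged quantity is an $l$-th derivative of $\max(1,\eta)(\mathcal G\mathcal M)_{ba}$ times $j$ derivatives of $\mathcal D$ or $\bar{\mathcal D}$, each of which is at most $\psi^2$. This settles $q\ge3$.

In root mean square over $a,b$, the entries of $\mathcal G$ and of $\max(1,\eta)\mathcal G\mathcal M$ are at most $\psi$. In the same sense, first derivatives of $\mathcal D$ are at most $\max(1,\eta)n^{-2}\|\mathcal G\|\|\mathcal G\|_2\prec\psi^3$. For $q=1$ we have $l=0$ and obtain $\psi^4$. For $q=2$ we gain the one extra factor $\psi$ that is needed. It comes from an off-diagonal entry when $l$ is even, and from a first derivative of $\mathcal D$ when $l=1$. This proves (5).

*Step 2.* Suppose the assumption of Step 1 holds on $[\eta_1,n^2]$, where $\eta_1\ge\eta_0$. By (4),
$$(1-\langle\mathcal M^2\rangle)\Lambda=-\langle D\rangle-\Lambda\langle\mathcal MD\rangle+\Lambda^2\langle\mathcal M^2\mathcal G\rangle .$$
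Moreover,
$$1-\langle\mathcal M^2\rangle=\eta/u+2u^2\tau(A^*A+u^2)^{-2}\ge\eta/u+2m^2\ge1/(8\phi).$$
A net argument now shows that, with overwhelming probability,
$$|\Lambda|\le\phi^{C_1}\big((n\eta)^{-1}+\psi|\Lambda|+|\Lambda|^2\big)$$
on the whole interval. Here $C_1$ is absolute and exceeds the exponents in (5). Take $C_0=3C_1+10$. Since $|\Lambda|\le2n^{-2}$ at $\eta=n^2$, continuity gives $|\Lambda|\le2\phi^{C_1}/(n\eta)$ throughout. Then (4) gives $|\mathcal G_{xy}|\prec\phi$ on the interval.

Finally, $\eta\operatorname{Im}\mathcal G_{xx}$ increases with $\eta$, and $|\partial_\eta\mathcal G_{xy}|\le(\operatorname{Im}\mathcal G_{xx}+\operatorname{Im}\mathcal G_{yy})/(2\eta)$. Thus $|\mathcal G_{xy}|\prec\phi\eta_1/\eta$ for $\eta<\eta_1$, and the assumption of Step 1 extends down to $\eta_1/\phi$. It is trivial for $\eta_1=1$, and boundedly many iterations reach $\eta_0$. ∎

### 3.2 Singular values and log-determinants

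**Theorem 9 (Least singular value bound [18]).** *Let $X$ have iid entries $\xi/\sqrt n$, where $\xi$ is fixed with finite nonzero variance. For all $K_1,K_2$ there is $K_3$ such that $\mathbb P(\sigma_{\min}(A+X)\le n^{-K_3})=O(n^{-K_2})$ for every deterministic $A$ with $\|A\|\le n^{K_1}$.*

The same bound holds for $\tilde X$, by conditioning on its non-Gaussian part. Put $L_\eta=\log\det(Z^*Z+\eta^2)$ and $\eta_*=n^{-1.001}$.

**Lemma 10.** *Let $w$ be independent of the noise and uniform in a disk about $0$ whose radius lies in $[n^{-1},n^{-1/4}]$. Let $Z$ be $A(w)+X$ or $A(w)+\tilde X$. Then*
$$\mathbb E|L_{\eta_*}-L_0|\to0,\qquad \mathbb E\big|L_0-n(V(z)-\log\delta^2)\big|\le\phi^C.$$

*Proof.* Proposition 8 applies by Lemma 6. By (2), $r^2\ge\delta^2/\phi$. Writing $L_0$ as a sum over eigenvalues therefore gives $\mathbb EL_0^2\le n^3$, and likewise $\mathbb EL_{\eta_*}^2\le n^3$. So we may discard events of probability $O(n^{-10})$. In particular, we may assume $\log(1/\sigma_{\min})\le O(\log n)$.

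We first show, by the distance argument of [16], that
$$\mathbb P(\sigma_{\min}(Z)\le\epsilon/n)\le\phi^C(\epsilon+n^{-1/4})\qquad(\epsilon\le1/2). \tag{6}$$
On this event, Proposition 8 at $\eta=1/n$ bounds the coordinates of the least left singular vector by $\phi^Cn^{-1/2}$. So at least $n\phi^{-C}$ coordinates $i$ have modulus at least $1/(2\sqrt n)$.

Let $v^{(i)}$ be a unit vector annihilated by the rows other than row $i$, chosen as a function of those rows. For the indices just found, $\|Zv^{(i)}\|\le2\epsilon/\sqrt n$. With $\eta=n^{-1/2}$, Cauchy–Schwarz then gives
$$|v^{(i)}_j|^2\le2\eta^2\big((Z^*Z+\eta^2)^{-1}\big)_{jj}\le\phi^Cn^{-1/2}.$$
For fixed $i$, the Berry–Esseen theorem applied to row $i$ shows that these two bounds hold together with probability at most $\phi^C(\epsilon+n^{-1/4})$. Markov's inequality gives (6).

Next, $\sum_j(1+n^2\sigma_j^2)^{-1}=\operatorname{Im}g(1/n)\prec\phi^C$. Splitting the singular values at $n^{-1.0005}$, we obtain
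$$0\le L_{\eta_*}-L_0\le\phi^C\big(n^{-0.001}+\mathbf 1\{\sigma_{\min}\le n^{-1.0005}\}\big).$$
Together with (6), this proves the first claim.

For the second, let $\mathcal U_\eta=\tau\log(A^*A+u^2)-m^2$. Then
$$\mathcal U_0=V-\log\delta^2,\qquad \partial_\eta\mathcal U_\eta=2m,\qquad \partial_\eta L_\eta=2n\operatorname{Im}g .$$
At $\eta=n^2$ we have $|L_\eta-n\mathcal U_\eta|\prec1$. Integrate Proposition 8 from there down to $\eta_0$. The remaining increments $L_{\eta_0}-L_{\eta_*}$ and $n(\mathcal U_{\eta_0}-\mathcal U_0)$ are $\prec\phi^C$, because $\eta\operatorname{Im}g$ is increasing and $m\le1$. ∎

### 3.3 Proof of Theorem 3

Let $\zeta=\kappa(z_0)(z-z_0)=\sqrt{\pi n\hat\rho(0)}\,w$, and let $\zeta_j$ be the rescaled eigenvalues. For real $f\in C_c^\infty(\mathbb C)$, Girko's formula reads $\sum_jf(\zeta_j)=\frac1{4\pi}\int\Delta f\,L_0\,d^2\zeta$. By Lemma 10, for both $X$ and $\tilde X$ this is within $o(1)$ in mean of
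$$\mathcal L=\frac1{4\pi}\int\Delta f\,L_{\eta_*}\,d^2\zeta .$$

Replace the entries of $X$ by those of $\tilde X$ one at a time. Since $L_\eta=\log|\det(H+W-i\eta)|$, an $l$-th derivative of $L_{\eta_*}$ in one entry is bounded by a sum of products of $l$ entries of $\mathcal G(\eta_*)$. By Proposition 8 these entries are $\prec\phi^Cn^{0.001}$ for every intermediate matrix. This remains true when the entry being replaced ranges over a disk of radius $n^{-0.4}$, and the entries of $\mathcal G(\eta_*)$ never exceed $1/\eta_*$.

Expanding to fourth order, each replacement changes $\mathbb Ee^{i\mathcal L}$ by at most
$$\phi^C\big(t\,n^{-2+0.004}+n^{-5/2+0.005}\big)=o(n^{-2}).$$
Thus all smooth linear statistics have the same limits for $X$ as for $\tilde X$, and Proposition 7 finishes the proof. ∎

## 4 Proof of Proposition 7

We use three facts about Gaussian matrices, proved in Section 5.

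**Lemma 11.** *Let $Y$ be a deterministic matrix plus an $(N-k)$ by $N$ standard Gaussian matrix, where $1\le k<N$. Then for every $K>0$,*
$$\mathbb P\big(\sigma_{\min}(Y)\le k/(K\sqrt N)\big)\le(e/K)^{2k}.$$

**Lemma 12.** *If $G$ is $k$ by $k$ standard Gaussian and $\Theta$ is deterministic, then*
$$0\le\mathbb E\log|\det(G+\Theta)|^2-\mathbb E\log|\det G|^2\le\frac{1+\log k}{k}\|\Theta\|_2^2 .$$

**Lemma 13 (Gaussian pencils).** *Let $G_k$ be $k$ by $k$ standard Gaussian and independent of $(\Sigma_k,E_k)$, where $\Sigma_k$ is a matrix and $E_k(\zeta)$ is a holomorphic matrix function on a disk about $0$ whose radius tends to infinity. Suppose that, in probability,*
$$\|\Sigma_k\|_2^2/k\to1,\qquad \|\Sigma_k\|^2/k\to0,\qquad \|E_k(\zeta)\|_2^2/k\to0\ \text{ locally uniformly.}$$
*Then the zeros of $\det(G_k+\zeta\Sigma_k+E_k(\zeta))$ converge in distribution to $\Xi$.*

Write $\tilde X=X'+hG$, with $G$ standard Gaussian and independent of $X'$. The parameters are
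$$h=\sqrt{t/n}=n^{-0.505},\qquad R=n^{-0.49},\qquad k=\lceil n^{0.53}\rceil,\qquad k'=\lceil n^{0.64}\rceil .$$
Let $A'=A(0)+X'$. Multiply on the left by a unitary matrix depending on $X'$, so that the rows of $A'$ become orthogonal and increase in length. This preserves (3), the zeros of the determinant, and the conditional law of $G$.

Call the first $k$ rows *top*, the next $k'-k$ rows *middle*, and the rest *bottom*. Write
$$h^{-1}(A(w)+\tilde X)S(w)=\begin{pmatrix}\Theta(w)+G_{\rm top}S(w)\\ Y(w)\end{pmatrix}, \tag{7}$$
where $\Theta(w)$ depends only on $X'$. Let $\mathcal F$ be the $\sigma$-field generated by $X'$ and the middle and bottom rows of $G$. The estimates in Steps 1–4 hold on an event in $\mathcal F$ of probability $1-o(1)$.

**Step 1: the first rows of $A'$ are short.** The function $y\mapsto\tau(A(0)^*A(0)+y)^{-1}$ equals $1$ at some point $y\ge1/\phi$, and has slope at most $-1$ to the left of it. As $t\ll1/\phi$, Proposition 8 applies to $A'/\sqrt{1-t}$. It gives $1/\phi\le\operatorname{Im}g\le2$ for $n^{-1/2}\le\eta\le n^{-1/4}$.

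For $j\in\{k,k'\}$, take $\eta=2\phi j/n$ and $s=8\phi\eta$. The singular values of this matrix satisfy
$$\sum_i\frac{\eta^2}{\sigma_i^2+\eta^2}\ge2j,\qquad \sum_{\sigma_i>s}\frac{\eta^2}{\sigma_i^2+\eta^2}\le\frac{2\eta^2}{s^2}\cdot2ns=j .$$
So at least $j$ of them are at most $16\phi^2j/n$. Hence $\|\Theta(0)\|\le\phi^Cn^{0.035}$, and the middle block of $A'/h$ has norm at most $\phi^Cn^{0.145}$.

Put $Y_0=Y(0)$ and $E(w)=Y(w)-Y_0$, and let $Y_{\rm b}$ be the bottom block of $Y_0$. We may assume that $\|X'\|\le\phi$, since $\mathbb E\|X'\|=O(1)$ [13], and that the middle and bottom blocks of $hG$ have norm at most $1$. Then $\|A(0)v\|\le\phi^C\|v\|+h\|Y_{\rm b}v\|$. By (3), for $|w|<1$,
$$\|(\Theta(w)-\Theta(0))v\|+\|E(w)v\|\le\phi^C\frac{|w|}h\big(\|v\|+h\|Y_{\rm b}v\|\big). \tag{8}$$
The bound on $\Theta$ does not involve the middle rows of $G$.

**Step 2: the kernel moves almost linearly.** Let $N_0$ be an $n$ by $k$ isometry onto $\ker Y_0$, and let $Y_0^+$ be the Moore–Penrose inverse. Lemma 11 gives $\|Y_0^+\|\le3n^{-0.03}$. Since $R/h=n^{0.015}$, for $|w|\le R$ we get from (8) that
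$$\|E(w)Y_0^+\|\le\theta:=n^{-0.01}.$$
Define
$$N_\perp(w)=-Y_0^+(I+E(w)Y_0^+)^{-1}E(w)N_0,\qquad N_1=-Y_0^+E'(0)N_0 .$$
Then $Y(w)(N_0+N_\perp)=0$ and $N_0^*N_\perp=N_0^*N_1=0$. Also,
$$\|N_\perp\|\le\theta,\qquad R\|N_1\|\le\theta,\qquad h\|Y_0N_\perp\|\le\phi^CR .$$

By Cauchy's estimate, $\|(E(w)-wE'(0))N_0\|\le\phi^CR^2/h$. Insert this and (8) into the identity $N_\perp=-Y_0^+E(w)(N_0+N_\perp)$. Since $R\sqrt k=O(n^{-0.225})$, we find $\|N_\perp-wN_1\|_2\le\theta\|N_\perp\|_2+n^{-1/5}$. Therefore
$$\|N_\perp(w)-wN_1\|_2\le2\theta|w|\|N_1\|_2+O(n^{-1/5}). \tag{9}$$

**Step 3: the non-Gaussian part of the top rows is negligible.** We claim that
$$\sup_{|w|\le R}\|\Theta(w)N_0\|_2^2\le kn^{-0.03}. \tag{10}$$

Condition on $X'$ and the bottom rows, and let $N'$ be an $n$ by $k'$ isometry onto $\ker Y_{\rm b}$. The middle block of $Y_0N'$ is $\Theta'+G'$, where $\|\Theta'\|\le\phi^Cn^{0.145}$ and $G'$ is standard Gaussian. We have $N_0=N'N''$, with $N''$ an isometry onto $\ker(\Theta'+G')$.

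Let $\Pi$ be the orthogonal projection onto $\ker G'$, a uniformly random $k$-dimensional subspace of $\mathbb C^{k'}$. Since $\|G'N''\|\le\|\Theta'\|$, Lemma 11 gives
$$\|(I-\Pi)N''\|\le3\sqrt{k'}\,\|\Theta'\|/k\le\phi^Cn^{-0.065}.$$

For $|w|=2R$, the matrix $\Theta(w)N'$ is fixed by the conditioning, has rank at most $k$, and has norm at most $\phi^Cn^{0.035}$ by (8). Thus
$$\mathbb E\|\Theta(w)N'\Pi\|_2^2=\frac k{k'}\|\Theta(w)N'\|_2^2\le\phi^Ckn^{-0.04},$$
$$\|\Theta(w)N'(I-\Pi)N''\|_2^2\le\phi^Ckn^{-0.06}.$$
Average over the circle $|w|=2R$. Markov's inequality and subharmonicity give (10).

**Step 4: reduction to a $k$ by $k$ determinant.** Multiply (7) on the right by the invertible matrix $(N_0+N_\perp,\ Y_0^+)$. The product is block triangular, and its lower diagonal block $I+EY_0^+$ is invertible.

We normalize the upper diagonal block. Let $U(w)=N_0^*S(N_0+N_\perp)=I+O(R)$, and define
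$$N_0+\hat N=S(N_0+N_\perp)U^{-1},\qquad \hat\Theta=\Theta(N_0+N_\perp)U^{-1}.$$
The eigenvalues in $|w|<R$ are then exactly the zeros, with multiplicity, of $\det F(w)$, where
$$F(w)=G_{\rm top}(N_0+\hat N(w))+\hat\Theta(w).$$
Here $N_0^*\hat N=0$ and $\|\hat N-N_\perp\|=O(R)$, so $\|\hat N\|=o(1)$ and $\hat N$ also satisfies (9). By (8)–(10),
$$\|\hat\Theta(w)\|_2^2\le3kn^{-0.03}+n^{0.08}\big(1+|w|^2\|N_1\|_2^2\big). \tag{11}$$

**Step 5: the speed of the kernel is the density.** Let $f$ be smooth and supported in the unit disk, with $\int f=1$. Put $\mathcal N=\sum_jf(w_j/R)$, where the $w_j$ are the eigenvalues in the variable $w$, and put $J=R^2\|N_1\|_2^2$.

Given $\mathcal F$, the matrix $F(w)$ has the law of $(G_k+\hat\Theta\Gamma^{-1/2})\Gamma^{1/2}$, where $\Gamma=I+\hat N^*\hat N$. We have $\log\det\Gamma=(1+o(1))\|\hat N\|_2^2$. So Lemma 12, (9) and (11) give, uniformly for $|w|\le R$,
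$$\mathbb E\big[\log|\det F(w)|^2\,\big|\,\mathcal F\big]=\mathbb E\log|\det G_k|^2+|w|^2\|N_1\|_2^2+o(1+J).$$
Integrating against $\frac1{4\pi}\Delta[f(w/R)]$ yields $\mathbb E[\mathcal N\mid\mathcal F]=J/\pi+o(1+J)$.

On the other hand, Lemmas 6 and 10 give
$$\mathbb E\big|\mathcal N-(1+o(1))nR^2\hat\rho(0)\big|\le\phi^C,$$
and $nR^2\hat\rho(0)\ge n^{0.02}/\phi$. Comparing the two estimates, the matrix $\tilde N_1=N_1/\sqrt{\pi n\hat\rho(0)}$ satisfies $\|\tilde N_1\|_2\to1$ in probability. Also $\|\tilde N_1\|\to0$, because $R\|N_1\|\le\theta$.

**Step 6: conclusion.** In the variable $\zeta$, the radius of the disk $|w|<R$ tends to infinity, and $F=G_k+\zeta\Sigma_k+E_k(\zeta)$ with
$$G_k=G_{\rm top}N_0,\qquad \Sigma_k=G_{\rm top}\tilde N_1,\qquad E_k=\hat\Theta+G_{\rm top}(\hat N-wN_1).$$
The columns of $N_1$ and $\hat N$ are orthogonal to those of $N_0$. Hence $G_k$ is standard Gaussian and independent of $(\Sigma_k,E_k)$.

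The law of large numbers gives $\|\Sigma_k\|_2^2/k\to1$. The formula
$$\mathbb E\big[\operatorname{tr}(\Sigma_k^*\Sigma_k)^2\,\big|\,\mathcal F\big]=k^2\operatorname{tr}(\tilde N_1^*\tilde N_1)^2+k\|\tilde N_1\|_2^4=o(k^2)$$
gives $\|\Sigma_k\|^2/k\to0$. By (9) and (11), $\mathbb E[\|E_k(\zeta)\|_2^2\mid\mathcal F]=o(k)$ uniformly on compact sets, and subharmonicity extends this to the supremum over such sets. Lemma 13 now proves Proposition 7. ∎

## 5 Gaussian matrices and Gaussian pencils

### 5.1 Proofs of Lemmas 11 and 12

Both proofs use the following fact. If $v$ is standard Gaussian in $\mathbb C^j$ and $a$ is fixed, then $\|v+a\|^2$ has the Gamma law with shape $j+\nu$, where $\nu$ is Poisson with mean $\|a\|^2$.

For Lemma 11, let $B=(YY^*)^{-1}$ and fix a unit vector $x$. After a rotation, $1/(x^*Bx)$ is the squared distance from one row to the span of the others, which has codimension $k+1$. Hence $\mathbb E(x^*Bx)^k\le1/k!$. The average of $(x^*Bx)^k$ over the unit sphere of $\mathbb C^{N-k}$ is at least $\|B\|^k/\binom{N-1}k$. Therefore
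$$\mathbb E\|B\|^k\le N^k/k!^2\le(e^2N/k^2)^k,$$
and Markov's inequality applies. ∎

For Lemma 12, write $|\det(G+\Theta)|^2$ as the product of the squared distances from each row to the span of the preceding rows. Suppose row $i$ is projected onto a subspace of dimension $j$. The digamma function increases by $1/l$ from $l$ to $l+1$. So the shift raises the expected logarithm of this factor by an amount between $0$ and $\|\Theta_i\|^2/j$, where $\Theta_i$ is row $i$ of $\Theta$. Average over the $k$ cyclic orderings of the rows. ∎

### 5.2 Proof of Lemma 13

By conditioning and passing to subsequences, we may assume that $\Sigma_k$ and $E_k$ are deterministic. Write $G_k^{-1}=\sqrt k\,V_1DV_2$, where $V_1,V_2$ are Haar unitary, $D=\operatorname{diag}(d_1\ge d_2\ge\cdots)$, and the three matrices are independent.

The variable $d_1$ is tight [7]. Lemma 11 and interlacing give $\mathbb P(d_{l+1}\ge K/l)\le(e/K)^{2l}$. So, at the cost of an arbitrarily small probability, we may condition on $D$ and assume that $d_l\le K/l$ for all $l$.

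Put $\mathcal W(\zeta)=(\zeta\Sigma_k+E_k(\zeta))/\sqrt k$. In terms of exterior powers,
$$p_k(\zeta):=\frac{\det(G_k+\zeta\Sigma_k+E_k(\zeta))}{\det G_k}=\sum_{j=0}^kk^j\operatorname{tr}\wedge^j(DV_2\mathcal WV_1).$$
For any operators $\mathcal A,\mathcal B$ on $\wedge^j\mathbb C^k$, Schur orthogonality gives
$$\big\|k^j\operatorname{tr}\big(\mathcal A\,(\wedge^jV_2)\,\mathcal B\,(\wedge^jV_1)\big)\big\|_{L^2}=k^j\binom kj^{-1}\|\mathcal A\|_2\|\mathcal B\|_2\le j^j\|\mathcal A\|_2\|\mathcal B\|_2. \tag{12}$$
We also have
$$\|\wedge^jD\|_2^2\le\frac{(\pi K)^{2j}}{(2j+1)!},\qquad \|\wedge^j\mathcal W\|_2^2\le\frac{\|\mathcal W\|_2^{2j}}{j!},$$
the first by the product formula for $\sinh$. For bounded $\zeta$, the $j$-th term of $p_k$ therefore has $L^2$ norm at most $O(K)^j/\sqrt{j!}$. This is summable, uniformly in $k$.

For fixed $j$, the map $\wedge^j$ is Lipschitz on Hilbert–Schmidt balls, uniformly in the dimension. So by (12) we may drop $E_k$ and replace $D$ by its leading $s$ by $s$ block $D_s$. The error in $L^2$ tends to zero as $k\to\infty$ and then $s\to\infty$. By subharmonicity the same holds for its supremum over compact sets.

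What remains is $\det(I_s+\zeta D_s\mathcal K)$, where $\mathcal K$ is the leading $s$ by $s$ block of $\sqrt k\,V_2\Sigma_kV_1$. The Gram matrix of the first $s$ columns of $\Sigma_kV_1$ has mean $(\|\Sigma_k\|_2^2/k)I_s$, and its entries have variance $O(\operatorname{tr}(\Sigma_k^*\Sigma_k)^2/k^2)=o(1)$. These columns are thus asymptotically orthonormal. Consequently $\mathcal K$ converges in law to a standard Gaussian matrix, independent of $D$.

This approximation does not depend on $\Sigma_k$ or $E_k$. The random holomorphic functions $p_k$ are therefore tight, and along any subsequence they have the same limit laws as in the case $\Sigma_k=I$, $E_k=0$. Every limit takes the value $1$ at the origin, so by Hurwitz's theorem the zeros also have the same limits. When $\Sigma_k=I$ and $E_k=0$, the zeros are the eigenvalues of $-G_k$, which converge to $\Xi$. ∎

## 6 Proofs of applications

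We begin with two lemmas. The first passes from a fixed point to a typical eigenvalue. The second shows that $\omega$ is rarely small.

**Lemma 14.** *Suppose $\delta\ge n^{-\gamma}$, and let $\mathcal R$ be a measurable set of $\phi$-regular points with $\int_{\mathcal R}\rho\to1$. Then $B_n$ is locally Ginibre.*

*Proof.* Let $f\ge0$ be continuous and supported in the unit disk, with $\int f=\pi$. If $z_0\in\mathcal R$ and $|\kappa(z_0)(\lambda-z_0)|\le1$, then $\kappa(\lambda)=(1+o(1))\kappa(z_0)$ by Lemma 6. So, uniformly in $\lambda$,
$$\int_{\mathcal R}f\big(\kappa(z_0)(\lambda-z_0)\big)\rho(z_0)\,d^2z_0\le\frac{1+o(1)}n .$$
Let $\Phi$ be a continuous function of configurations with values in $[0,1]$, and let $\Phi_j$ be its value on the configuration rescaled about $\lambda_j$. Then
$$\mathbb E\,\frac1n\sum_j\Phi_j\ge(1-o(1))\int_{\mathcal R}\mathbb E\Big[\sum_jf\big(\kappa(z_0)(\lambda_j-z_0)\big)\Phi_j\Big]\rho(z_0)\,d^2z_0 .$$
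By Theorem 3 and Fatou's lemma, along any sequence of points $z_0\in\mathcal R$ the inner expectation has lower limit at least
$$\mathbb E\sum_{\zeta\in\Xi}f(\zeta)\Phi(\Xi-\zeta)=\mathbb E\Phi(\Xi^0).$$
Hence $\liminf\mathbb E\frac1n\sum_j\Phi_j\ge\mathbb E\Phi(\Xi^0)$. Applying this also to $1-\Phi$ gives convergence. ∎

For $y>0$, let $\nu_y$ be the measure with density $\frac1\pi\ell_{z\bar z}(z,y)$. It has mass one, since $\ell(z,y)=\log|z|^2+o(1)$ at infinity.

**Lemma 15.** *The function $\rho$ is a probability density, and $\int_{\{\omega\le y\}}\rho=\nu_y\{\omega\le y\}$ for almost every $y>0$. For all $0<y<1$,*
$$\int_{\{\omega\le y\}}\rho\le\frac6{\delta^2\log(1/y)} .$$

*Proof.* By Sard's theorem, for almost every $y$ the bounded set $\{\omega>y\}$ has smooth boundary. The function $V-\ell(\cdot,y)+y/\delta^2$ is nonnegative, is smooth on $\Omega$, and vanishes on this boundary. Its gradient therefore vanishes there too. Green's theorem gives
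$$\epsilon(y):=1-\int_{\{\omega>y\}}\rho=\nu_y\{\omega\le y\}.$$

The density of $\nu_y$ is $y\tau(PQ)/\pi\le y\tau(Q^2)/\pi$. Hence
$$\int_0^1\epsilon(y)\frac{dy}y\le\frac1\pi\int_{\mathbb C}\int_{\omega(z)}^1\tau(Q^2)\,dy\,d^2z .$$
Since $\tau(Q^2)=-\ell_{yy}$ and $\ell_y\le\delta^{-2}$ for $y>\omega(z)$, the inner integral is at most $\delta^{-2}$. For $|z|\ge2$ it is also at most $(|z|-1)^{-4}$. The right side is thus at most $6/\delta^2$.

As $\epsilon$ is nonnegative and nondecreasing, $\epsilon(y)\log(1/y)\le6/\delta^2$. Letting $y\to0$ gives $\int\rho=1$, and the other claims follow. ∎

### 6.1 Proof of Theorem 4

Take $S=I$ and $r=\delta$. On $\Omega$, at $y=\omega$, we have $P,Q\ge1/10$, so (2) gives $\pi\rho\ge\omega/100$. Since $\delta^2\ge\omega(z_0)\ge n^{-c/3}$,
$$r^2\rho(z_0)\ge n^{-2c/3}/(100\pi)\ge1/\phi .$$
The other conditions of Definition 2 are immediate. ∎

### 6.2 Proof of Theorem 1

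Suppose $\delta^2\log n\to\infty$. By Lemma 15, the set $\{\omega>n^{-c/3}\}$ has $\rho$-measure $1-o(1)$. Its points are regular by Theorem 4, so Lemma 14 applies.

Conversely, suppose $\delta^2\log n\le K$ along a subsequence. Fix a small $\epsilon>0$ and a large $L$, and put $a=(\epsilon n)^{-1/2}$ and $s=\delta/\sqrt n$. Let $M$ be the diagonal matrix that has each point of $a\mathbb Z[i]\cap\{|z|\le1/2\}$ as a double eigenvalue, with all other eigenvalues equal to $1$.

If $p$ is one of these lattice points and $Ls\le|z-p|\le a/2$, then
$$q:=s^2\sum_j|M_{jj}-z|^{-2}\le2L^{-2}+C\epsilon K+o(1).$$
Distinct principal minors of $X$ are orthogonal in $L^2$, and a minor of size $j$ has second moment $j!\,n^{-j}$. Expanding the determinant gives
$$\mathbb E\left|\frac{\det(B-z)}{\det(M-z)}-1\right|^2\le\sum_{j\ge1}q^j .$$

Choose $L$ and $\epsilon$ so that $q$ is a sufficiently small constant. By subharmonicity, with probability at least $1/2$ the ratio is within $1/2$ of $1$ on both circles $|z-p|=2Ls$ and $|z-p|=a/4$. Rouché's theorem then shows that each of the two disks contains exactly two eigenvalues. The ratio of their radii is $8L\delta\sqrt\epsilon$, which tends to zero.

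So, with probability bounded below, the distance from a uniformly chosen eigenvalue to its nearest neighbor is $o(1)$ times the distance to its second nearest neighbor. This ratio is unchanged by rescaling, and it is almost surely positive for $\Xi^0$. No rescaling can therefore converge to $\Xi^0$. ∎

### 6.3 Proof of Theorem 5

Put $d=b+1$, $T=T_d$, $\delta=n^{-\gamma}$ and $v(z)=(1,z,\dots,z^{d-1})^{\mathsf T}$. The functions $\ell$, $\omega$ and $\rho$ can be computed from a single block. We have
$$(T-z)v(z)=-z^de_d,\qquad \|(T-z)^{-1}\|_2^2\le d^2\min(1,|z|)^{-2d}. \tag{13}$$
Define $s_0<s_1<1$ by $s_0^{2d}=\delta^2/(2d)$ and $s_1^{2d}=d\delta^2$. The second formula in (13) gives $\Omega\subset\{|z|<s_1\}$.

We first show that $\omega$ is usually large. Choose $y\in[\delta^2/\phi,2\delta^2/\phi]$ for which the identity in Lemma 15 holds. By (13), $\sigma_{\min}(T-z)\le|z|^d$, so $\omega(z)>y$ for $|z|\le s_0$.

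The function $\ell(\cdot,y)$ is radial. Hence for $|z|<1$,
$$\int\log^+\frac{|z'|^2}{|z|^2}\,d\nu_y(z')=\ell(z,y)-\log|z|^2\le yd\,|z|^{-2d}.$$
Taking $|z|^{2d}=s_0^{2d}/e$ gives
$$\int_{\{\omega\le y\}}\rho\le\nu_y\{|z'|>s_0\}\le4ed^3/\phi\to0 .$$

Next let $r=s_1/d^3$. The points with $r^2\rho<1/\phi$ have $\rho$-measure at most $\pi s_1^2/(r^2\phi)=\pi d^6/\phi$, which also tends to zero.

It remains to construct $S$. For $|z_0|<s_1$ and $|z-z_0|<r$, set
$$S(z)=I+(v(z)-v(z_0))e_1^{\mathsf T}$$
on each block. Then $\|S(z)-I\|\le2d^{-3/2}\le1$ and $|z^d-z_0^d|\le2d^{-3/2}\delta\le\delta$.

Write $x\in\mathbb C^d$ as $x_1v(z_0)+x'$, so that $x'_1=0$. The recursion $x'_{j+1}=z_0x'_j+((T-z_0)x)_j$ gives $\|x'\|\le d\|(T-z_0)x\|$. Finally,
$$\big((T-z)S(z)-(T-z_0)\big)x=-x_1(z^d-z_0^d)e_d-(z-z_0)x',$$
and this has norm at most $\delta\|x\|+\|(T-z_0)x\|$. The inequality passes to direct sums. So the regular points have $\rho$-measure $1-o(1)$, and Lemma 14 completes the proof. ∎
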